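\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Brownian paths are sets of spectral synthesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B^H$ be a fractional Brownian motion in $\R^d$, $b$ an $H$-H\"older drift and $E$ a uniformly perfect compact set of times, for instance an interval or a self-similar Cantor set. We prove that $(B^H+b)(E)$ is almost surely a set of spectral synthesis for the Fourier algebra when $H\le 1/2$, and also when $H>1/2$ and the Assouad dimension of $E$ is less than $2-2H$. The main step is a sampling inequality, which bounds the $L^2$ norm of a function on a thin sausage by its values on the path, with an error that loses two logarithms. As an application, the path of ordinary Brownian motion obeys spectral synthesis in every dimension.
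\end{abstract}

\maketitle

\section{Introduction}

Spectral synthesis asks whether a bounded function on $\R^d$ can be recovered from the exponentials whose frequencies lie in its spectrum. Let $A=A(\R^d)$ be the algebra of functions
\[
f(x)=\int_{\R^d}e^{i\xi\cdot x}\widehat f(\xi)\,d\xi,\qquad \|f\|_A=\int_{\R^d}|\widehat f(\xi)|\,d\xi<\infty .
\]
The elements of its dual are called pseudomeasures. A closed set $K$ is a \emph{set of spectral synthesis} if
\begin{equation}\label{def}
\langle S,f\rangle=0
\end{equation}
for every pseudomeasure $S$ supported by $K$ and every $f\in A$ vanishing on $K$. Equivalently, every such $S$ lies in the weak-star closed span of the point masses on $K$.

Schwartz \cite{Sch} showed that the unit sphere of $\R^d$, $d\ge3$, is not a set of synthesis. Malliavin \cite{Mal} found counterexamples in every non-discrete locally compact abelian group. In the positive direction, Herz proved synthesis for the ternary Cantor set \cite{Herz1} and for the circle \cite{Herz2}. Domar \cite{Dom1} proved it for sufficiently smooth curves in $\R^3$ with non-vanishing torsion, and he also constructed a $C^\infty$ curve for which it fails \cite{Dom2}. These positive results depend on arithmetic or differentiable structure. For a general compact set of box dimension $s$, the method of Beurling and Pollard gives \eqref{def} when $f$ is H\"older continuous of order greater than $s/2$; see \cite{Pol,Kah70}, and \cite{ST} for extensions. A general element of $A$ has no such regularity.

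Brownian images are among the standard examples in the theory of thin sets. Kahane \cite[Chapters 17 and 18]{Kah85} proved that $B^H(E)$ is almost surely a Salem set of dimension $\dim(E)/H$ when this number is less than $d$. Later work on the Fourier decay of Brownian sets includes \cite{FS,LL}. For extremely thin $E$, the linear Brownian image is a Kronecker set, and so obeys synthesis by a theorem of Varopoulos; see \cite{Kah70,Kah85}. Apart from such cases, and trivial ones like an interval, we know of no result that decides synthesis for a Brownian image. The first question is the following: is the path of Brownian motion in the plane, or in space, a set of spectral synthesis? Fourier decay offers no encouragement. In $\R^3$ the path and the sphere are both Salem sets of dimension two, and it is the decay of the surface measure that produces Schwartz's pseudomeasure.

Our objective is to show that the answer is positive. More generally, Theorem \ref{main} states that for every uniformly perfect compact set $E$ and every $H$-H\"older function $b$,
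\begin{equation}\label{result}
(B^H+b)(E)\ \text{is almost surely a set of spectral synthesis},
\end{equation}
provided that $H\le1/2$ or that the Assouad dimension of $E$ is less than $2-2H$. There is no condition on $d$.

Section 2 contains the preliminaries. Its main result turns a comparison of two random measures on each fixed set into a comparison of $L^2$ norms that is uniform over a convex class of functions. The method is the entropic descent of Burstein, Iosevich and Krause \cite{BIK}, who used it to remove a logarithm from the restricted isometry bound of Haviv and Regev \cite{HR}. That saving is essential here. Restricted isometry has also been applied, in \cite{ILY}, to a finite quantitative problem on $\mathbb Z_N^d$ that goes by the name of spectral synthesis.

Points on a path are far from independent samples, and Section 3 supplies the substitute for independence. We show that the volume of the sausage inside a given set is at most a constant times the number of sampled visits of the path to that set, up to an error with an exponential tail. The error does not grow with the length of the path.

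In Section 4 we combine these two results. At the spatial scale $r=2^{-Hk}$ we obtain, simultaneously for all $g\in A$ with a polynomial bound on their frequencies, an inequality of the form
\begin{equation}\label{outline}
r^{-d}\int_{\text{sausage}}|g|^2\le k^{C}\sum_{\text{samples}}|g|^2+Ck^2\Big(\int|\widehat g(\xi)|\min\{1,k^Cr(1+|\xi|)\}\,d\xi\Big)^2+o(1).
\end{equation}

Section 5 is devoted to \eqref{result}. By the Beurling--Pollard argument, it suffices to make the left side of \eqref{outline} small, along some sequence of scales, when $g$ is a suitable mollification of $f$. Because $f$ vanishes on the image, the first term on the right can be made negligible. The second is $Ck^2a_k^2$, where $a_k$ is essentially the mass of $\widehat f$ in the annulus $k^{-C}\le r|\xi|\le k^C$. Integrability of $\widehat f$ gives $\sum a_k/\log k<\infty$, and hence $\liminf ka_k=0$. This last step would fail if $k^2$ were replaced by any larger power of $k$. Applications are given in Section 6, and two routine Gaussian estimates are proved in the appendixes.

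We end with some notation. We write $|\cdot|$ for the Euclidean norm, and $K^{(r)}$ for the closed $r$-neighbourhood of $K$. The characteristic function of a probability measure or density $\nu$ is $\chi_\nu$. The centred Gaussian density with covariance $vI_d$ is $p_v$, and $P_vh=p_v*h$, $P_0h=h$. Positive constants $c,C$ may change from line to line and never depend on the scale $k$.

\section{Preliminaries on time sets and random measures}

Let $W$ be a Brownian motion in $\R^d$ with filtration $(\F_t)$, where $\F_t$ is trivial for $t\le0$, and put
\[
R(t)=\sqrt{2H}\int_0^t(t-u)^{H-1/2}\,dW(u).
\]
The normalisation of $B^H$ is immaterial for us. By the representation of Mandelbrot and Van Ness \cite{MVN}, we may therefore assume that
\begin{equation}\label{mvn}
B^H=R+\Xi ,
\end{equation}
where $\Xi$ is independent of $W$ and smooth on $(0,\infty)$. We shall freeze the independent summand $\Xi$ and regard it as part of the drift, a device also used in \cite{EH}. Indeed, by Fubini's theorem, an almost sure statement about the path on $[1/2,3]$ holds for $B^H+b$, for every $H$-H\"older $b$, as soon as it holds for $R+b$, for every such $b$.

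\begin{definition}
A non-empty compact set $E\subset\R$ is \emph{uniformly perfect} if there is $\delta\in(0,1)$ such that for all $t\in E$ and $0<\rho\le1$ some $s\in E$ satisfies $\delta\rho\le|s-t|\le\rho$. Its \emph{Assouad dimension} $\dim_AE$ is the infimum of the $\beta>0$ for which
\begin{equation}\label{assouad}
\#(T\cap I)\le Cm^\beta
\end{equation}
whenever $T\subset E$ is $\rho$-separated and $I$ is an interval of length $m\rho$, $m\ge1$.
\end{definition}

Intervals and Ahlfors--David regular sets of positive dimension are uniformly perfect. For these sets $\dim_A$ equals the Hausdorff dimension.

In Sections 2--4 we fix a uniformly perfect set $E\subset[1,2]$ and an exponent $\beta\in(0,1]$ satisfying \eqref{assouad}, and we assume that
\begin{equation}\label{hyp}
H=1/2\qquad\text{or}\qquad \beta<2-2H .
\end{equation}
For $H\le1/2$ the choice $\beta=1$ is always available.

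\begin{lemma}\label{measure}
There are a probability measure $\mu$ with support $E$ and constants $\alpha>0$ and $\varepsilon\in(0,1]$ such that, writing $\mu(t,\rho)=\mu([t-\rho,t+\rho])$,
\[
c\,(\rho'/\rho)^{\alpha}\le\frac{\mu(t,\rho')}{\mu(t,\rho)}\le C(\rho'/\rho)^{\varepsilon}\qquad(t\in E,\ 0<\rho'\le\rho\le2).
\]
\end{lemma}

\begin{proof}
By the theorem of Vol'berg and Konyagin \cite{VK}, every compact subset of $\R$ is the support of a doubling measure. This gives the lower bound. Given $t$ and $\rho\le1$, take $s$ as in the definition. The intervals of radius $\delta\rho/4$ about $s$ and $t$ are disjoint and lie in $[t-2\rho,t+2\rho]$. By doubling, the first has measure at least $c\mu(t,2\rho)$. Hence $\mu(t,\delta\rho/4)\le(1-c)\mu(t,2\rho)$, and iteration gives the upper bound.
\end{proof}

For a real random variable $U$, set
\[
\|U\|_*=\inf\{a>0:\ \E\exp(U^+/a)\le2\}.
\]
This is an Orlicz norm of the positive part $U^+$. It is therefore monotone, positively homogeneous, and subadditive for sums and integrals. If $\E e^U\le1$, then $\|U\|_*\le1$. If $U\le a$ for a constant $a\ge0$, then $\|U\|_*\le2a$. If $\|U\|_*\le1$, then $\PP(U>x)\le2e^{-x}$ for $x\ge0$.

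We now come to the main result of this section.

\begin{proposition}\label{entropy}
Let $M\ge2$, and let $\X\subset\R^{d_1}$ and $\Theta\subset\R^{d_2}$ be compact sets of diameter at most $M$. Let $\Phi:\Theta\times\X\to[-1,1]$ be $M$-Lipschitz in each variable. Suppose that $\omega_1,\omega_2$ are random finite measures on $\X$ such that
\[
\|\omega_1(G)-\omega_2(G)\|_*\le1\qquad\text{for every Borel set }G\subset\X .
\]
Then, outside an event of probability at most $C/M$, every function $u=\int\Phi(\theta,\cdot)\,q(d\theta)$, with $q$ a probability measure on $\Theta$, satisfies
\[
\int u^2\,d\omega_1\le C\Big(\int u^2\,d\omega_2+\log^2M+M^{-2}\omega_1(\X)\Big).
\]
The constant $C$ depends only on $d_1$ and $d_2$.
\end{proposition}

\begin{remark}
The decomposition into level sets used below is as in \cite{HR}. Charging the corrections at all levels to a single relative entropy is the idea of \cite{BIK}. We give the proof because the results of those papers concern rows sampled at random from a matrix.
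\end{remark}

\begin{proof}[Proof of Proposition \ref{entropy}]
Choose $M^{-2}$-nets $\X_0\subset\X$ and $\Theta_0\subset\Theta$ with at most $M^C$ points each. Let $\ell_*=\lfloor\log_2M\rfloor$. The alphabet $\X_0\times\{\pm2^{-\ell}:1\le\ell\le\ell_*\}$ has at most $M^{C_0}$ letters. To a word $w=((x_1,a_1),\dots,(x_n,a_n))$, of length $|w|=n\ge0$, attach the probability $q_w$ on $\Theta_0$ proportional to $\exp(\sum_ja_j\Phi(\theta,x_j))$. Put
\[
u_w=\sum_{\theta\in\Theta_0}q_w(\theta)\Phi(\theta,\cdot),\qquad G_{w,\ell}=\{|u_w|>5\cdot2^{-\ell}\}.
\]
These sets are deterministic. By a union bound, outside an event of probability at most $C/M$ we have
\begin{equation}\label{words}
\omega_1(G_{w,\ell})\le\omega_2(G_{w,\ell})+(C_0+2)(|w|+1)\log M\qquad\text{for all }w\text{ and }\ell\le\ell_* .
\end{equation}

Now let $q$ be given. Move it to a probability $\tilde q$ on $\Theta_0$ by a nearest point map. The corresponding function $\tilde u$ satisfies $|\tilde u-u|\le1/M$. We build a word in stages $\ell=1,\dots,\ell_*$, starting from the empty word. At stage $\ell$, as long as some $x\in\X_0$ has $|\tilde u(x)-u_w(x)|>2^{-\ell}$, we append the letter $(x,a)$, where $a=\pm2^{-\ell}$ has the sign of $\tilde u(x)-u_w(x)$. By Hoeffding's lemma, this changes the relative entropy $\sum\tilde q\log(\tilde q/q_w)$ by
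\[
-a\tilde u(x)+\log\sum_\theta q_w(\theta)e^{a\Phi(\theta,x)}\le-a\big(\tilde u(x)-u_w(x)\big)+\frac{a^2}2\le-\frac{4^{-\ell}}2 .
\]
The relative entropy is non-negative, and initially it is at most $\log\#\Theta_0$. So every stage ends. If $w_\ell$ denotes the word at the end of stage $\ell$, then $\sum_\ell4^{-\ell}(|w_\ell|-|w_{\ell-1}|)\le2\log\#\Theta_0$, whence
\begin{equation}\label{length}
\sum_{\ell\le\ell_*}4^{-\ell}|w_\ell|\le C\log M .
\end{equation}

On $\X$ we have $|u-u_{w_\ell}|\le2^{-\ell}+3/M\le4\cdot2^{-\ell}$. Thus $G_\ell=G_{w_\ell,\ell}$ satisfies $\{|u|>9\cdot2^{-\ell}\}\subset G_\ell\subset\{|u|>2^{-\ell}\}$, and consequently
\[
\frac{u^2}{324}-M^{-2}\le\sum_{\ell\le\ell_*}4^{-\ell}\one_{G_\ell}\le\frac43u^2 .
\]
Multiply \eqref{words}, with $w=w_\ell$, by $4^{-\ell}$. Summing over $\ell$ and using \eqref{length} completes the proof.
\end{proof}

\section{Comparison of the sausage with the sampled path}

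In this section we work at unit scale, on a long time interval. Let $D\ge1$, let $k$ be a large integer, and put
\begin{equation}\label{Lambda}
\Lambda=k^{8/(H\beta)} .
\end{equation}
Let $X=R+b$, where $|b(t)-b(s)|\le D|t-s|^H$. Let $s_1\le\dots\le s_N$ be times in $[2^k,2^{k+1}]$, at most $Dm^\beta$ of which lie in any interval of length $m\ge1$. In particular $N\le D2^k$. Set $J_n=[s_n-2,s_n+2]$. Finally, let $h_n:\R^d\to[0,1]$ be random functions, with $h_n$ jointly measurable for $\F_{s_n-\Lambda}$ and the Borel field.

\begin{proposition}\label{sausage}
There are constants $C$ and $k_0$, depending only on $d,H,\beta$ and $D$, such that for $k\ge k_0$
\[
\Big\|\sum_{n}\int_{X(J_n)^{(1)}}h_n(x)\,dx-C\sum_nh_n(X(s_n))\Big\|_*\le C .
\]
\end{proposition}

We need two lemmas. The first is a standard martingale estimate.

\begin{lemma}\label{mart}
Let $m\ge1$ and $\E_n=\E[\,\cdot\mid\F_{s_n-m}]$. Let $U_n\ge0$ be $\F_{s_n+2}$-measurable.
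\begin{itemize}
\item[i)] If $\lambda>0$ and the $e^{\lambda U_n}$ are integrable, then
\[
\Big\|\sum_nU_n-\lambda^{-1}\sum_n\E_n[e^{\lambda U_n}-1]\Big\|_*\le Cm^\beta/\lambda .
\]
\item[ii)] If $U_n\le1$ for all $n$, then
\[
\Big\|\sum_nU_n-2\sum_n\E_nU_n\Big\|_*+\Big\|\sum_n\E_nU_n-2\sum_nU_n\Big\|_*\le Cm^\beta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=\lceil D(3m)^\beta\rceil$, so that $s_{n+q}-m>s_n+2$. The variables $V_n=\lambda U_n-\E_n[e^{\lambda U_n}-1]$ are $\F_{s_n+2}$-measurable and satisfy $\E_ne^{V_n}\le1$. By successive conditioning, their sum over a residue class modulo $q$ has exponential moment at most one. Adding the $q$ classes gives i).

The first term in ii) is bounded by taking $\lambda=1$ and using $e^u-1\le2u$ on $[0,1]$. For the second, repeat the argument with $V_n=\frac12\E_nU_n-U_n$, using $e^{-u}\le1-u/2$ on $[0,1]$.
\end{proof}

For $1\le m\le\Lambda$, let $Y_n(m)=\E[X(s_n)\mid\F_{s_n-m}]$. For large $k$ we have $\Lambda\le2^k$. The difference $X(s_n)-Y_n(m)$ then has density $p_{m^{2H}}$ and is independent of $\F_{s_n-m}$. Define
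\[
\Sigma(v)=\sum_nP_vh_n(X(s_n)),\qquad \Sigma(m,v)=\sum_nP_vh_n(Y_n(m)).
\]
Both sums lie in $[0,N]$, and $\Sigma(0)$ is the second sum in Proposition \ref{sausage}. Since $h_n$ is known at time $s_n-m$, Lemma \ref{mart} ii) gives, for $v\ge0$,
\begin{equation}\label{shift}
\|\Sigma(v)-2\Sigma(m,v+m^{2H})\|_*+\|\Sigma(m,v+m^{2H})-2\Sigma(v)\|_*\le Cm .
\end{equation}
This estimate preserves the total variance. The next lemma shows that additional smoothing can be removed.

\begin{lemma}\label{smooth}
If $k$ is large, $m\ge1$, $l\ge2$ and $lm^H\le\Lambda^{H/2}$, then
\[
\|\Sigma(m,l^2m^{2H})-C\Sigma(0)\|_*\le Cl^{2/H}m^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{shift} with $v=(l^2-1)m^{2H}$, it is enough to prove that
\begin{equation}\label{claim}
\|\Sigma(v)-C\Sigma(0)\|_*\le Cv^{1/H}\qquad(3\le v\le\Lambda^H).
\end{equation}
For $v\ge3$ we have
\[
\frac{p_{v^2+v}(y)}{p_{v^2}(y)}\le\exp\Big(\frac{|y|^2}{2v^3}\Big),\qquad
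\frac{p_{v^2+v}(y)}{p_{2v^2}(y)}\le2^{d/2}\exp\Big(-\frac{|y|^2}{8v^2}\Big).
\]
Use the first bound when $|y|^2\le v^3$ and the second otherwise. With $\eta(v)=2^{2+d/2}e^{-v/8}$, this gives
\[
2p_{v^2+v}\le2e^{1/2}p_{v^2}+\tfrac12\eta(v)p_{2v^2}.
\]
Take $m=v^{1/H}\le\Lambda$, so that $m^{2H}=v^2$. As $4e^{1/2}<7$, we get
\begin{align*}
\Sigma(v)-7\Sigma(0)-\eta(v)\Sigma(v^2)\le{}&\big[\Sigma(v)-2\Sigma(m,v^2+v)\big]+2e^{1/2}\big[\Sigma(m,v^2)-2\Sigma(0)\big]\\
&+\tfrac12\eta(v)\big[\Sigma(m,2v^2)-2\Sigma(v^2)\big].
\end{align*}
Each bracket is controlled by \eqref{shift}. Hence
\begin{equation}\label{rec}
\|\Sigma(v)-7\Sigma(0)-\eta(v)\Sigma(v^2)\|_*\le C_1v^{1/H}.
\end{equation}

Fix $v_0\ge3$ such that $\eta(v)v^{1/H}\le1/2$ for $v\ge v_0$, and let $C_2=2C_1+2$. We claim that
\[
\|\Sigma(v)-14\Sigma(0)\|_*\le C_2v^{1/H}\qquad(v_0\le v\le\Lambda^H).
\]
If $v\ge\Lambda^{H/2}$, then $v\ge k^4$ and $\eta(v)\Sigma(v^2)\le\eta(k^4)D2^k\le1$, so the claim follows from \eqref{rec}. If $v<\Lambda^{H/2}$ and the claim holds for $v^2$, then \eqref{rec} and $7+14\eta(v)\le14$ give
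\[
\|\Sigma(v)-14\Sigma(0)\|_*\le C_1v^{1/H}+\eta(v)C_2v^{2/H}\le C_2v^{1/H}.
\]
The claim follows by descending induction. For $3\le v<v_0$ we use $p_v\le Cp_{v_0}$, and \eqref{claim} is proved.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sausage}]
We first separate the contributions of the recent and the remote past to the size of $X(J_n)$. For $t\in J_n$ write $R(t)=\sum_{i\ge2}R_{n,i}(t)$. Here $R_{n,2}(t)$ is the part of the stochastic integral over $[s_n-4,t]$. For $i\ge3$, $R_{n,i}(t)$ is the part over $[s_n-2^i,s_n-2^{i-1}]\cap[0,\infty)$. The sum is finite.

Start at the left endpoint of $J_n$, and mark the successive times in $J_n$ at which $R_{n,2}$ has moved a distance $1$ from its position at the previous mark. Let $Z_{n,2}$ be the number of marks, the starting point included. If $H\ne1/2$, choose $\gamma\in(\beta,2-2H)$ and put
\[
Z_{n,i}=2^{(1-H-\gamma/2)i}\sup_{J_n}|R_{n,i}'|\qquad(i\ge3).
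\]
If $H=1/2$, the $R_{n,i}$ with $i\ge3$ are constant on $J_n$, and we put $\gamma=2$ and $Z_{n,i}=0$. In both cases $\gamma>\beta$. The variable $Z_{n,i}$ is $\F_{s_n+2}$-measurable and depends only on the increments of $W$ after time $s_n-2^i$. Moreover,
\begin{equation}\label{tail}
\PP(Z_{n,i}\ge z)\le C\exp(-c_02^{\gamma i}z)\qquad(z\ge1,\ i\ge2).
\end{equation}
For $i=2$ this is Lemma \ref{cross} in Appendix A. For $i\ge3$ we have $t-u\ge2^{i-2}$ in the integral defining $R_{n,i}$. The coordinates of $R_{n,i}'(t)$ and $R_{n,i}''(t)$ are therefore Gaussian with variance at most $C2^{-(2-2H)i}$. Since $\sup|R_{n,i}'|\le|R'_{n,i}(s_n)|+\int_{J_n}|R_{n,i}''|$, we obtain $\PP(Z_{n,i}\ge z)\le2\exp(-c2^{\gamma i}z^2)$, which implies \eqref{tail}.

Let $Z_n=\max_iZ_{n,i}\ge1$. The function $\sum_{i\ge3}R_{n,i}$ is $CZ_n$-Lipschitz on $J_n$. Cut $J_n$ at the marks and at the points of a grid of mesh $1/Z_n$. This gives at most $CZ_n$ intervals, on each of which $X$ oscillates by at most $C$. Thus $X(J_n)^{(1)}$ has volume at most $C_3Z_n$ and lies within distance $C_3Z_n$ of $X(s_n)$. It follows that
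\begin{equation}\label{split}
\int_{X(J_n)^{(1)}}h_n\le\sum_{i\ge2}U_{n,i},\qquad
U_{n,i}=\one_{\{Z_{n,i}\ge1\}}\min\Big\{C_3Z_{n,i},\int_{|x-X(s_n)|\le C_3Z_{n,i}}h_n(x)\,dx\Big\}.
\end{equation}

Put $\lambda_i=c_02^{\gamma i}/(4C_3)$. By \eqref{tail},
\begin{equation}\label{moment}
\E\big[e^{2\lambda_iC_3Z_{n,i}};\,Z_{n,i}\ge1\big]\le C\exp(-c2^{\gamma i}).
\end{equation}
Apply Lemma \ref{mart} i) with $m=2^i$ and $\lambda=\lambda_i$, and sum over $i$. Since $\sum_i2^{(\beta-\gamma)i}<\infty$, we find
\begin{equation}\label{comp}
\Big\|\sum_{i,n}U_{n,i}-\sum_i\Delta_i\Big\|_*\le C,\qquad
\Delta_i=\lambda_i^{-1}\sum_n\E\big[e^{\lambda_iU_{n,i}}-1\mid\F_{s_n-2^i}\big].
\end{equation}

It remains to compare $\sum_i\Delta_i$ with $\Sigma(0)$. By \eqref{moment}, $\Delta_i\le CN\exp(-c2^{\gamma i})$. If $2^i>\Lambda^{1/4}$, then $2^{\gamma i}\ge k^2$. These indices therefore contribute at most a constant.

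Suppose now that $m=2^i\le\Lambda^{1/4}$. Write $Z=Z_{n,i}$ and $\zeta=X(s_n)-Y_n(m)$. The pair $(Z,\zeta)$ is independent of $\F_{s_n-m}$. Using $e^x-1\le xe^x$, we bound the $n$th term of $\Delta_i$ by
\[
\int h_n(Y_n(m)+y)\,\E\big[e^{\lambda_iC_3Z};\ Z\ge1,\ |\zeta|+C_3Z\ge|y|\big]\,dy .
\]
By the Cauchy--Schwarz inequality, \eqref{tail} and \eqref{moment}, the expectation is at most $C\exp(-c2^{\gamma i}-c|y|/m^H)$. Also
\[
e^{-c|y|/m^H}\le Cm^{Hd}\sum_{l\ge2}l^de^{-cl}p_{l^2m^{2H}}(y),
\]
as one sees from the single term with $l-2\le|y|/m^H<l-1$. Therefore
\[
\Delta_i\le C\sum_{l\ge2}2^{Hdi}\,l^d\exp(-c2^{\gamma i}-cl)\,\Sigma(2^i,l^22^{2Hi}).
\]
The terms with $l>\Lambda^{H/4}$ have $l\ge k^2$. Since $\Sigma\le N$, their sum over $i$ and $l$ is at most a constant. Lemma \ref{smooth} applies to all the other terms, and the coefficients remain summable after multiplication by $l^{2/H}4^i$. Hence $\|\sum_i\Delta_i-C\Sigma(0)\|_*\le C$. Together with \eqref{split} and \eqref{comp}, this proves the proposition.
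\end{proof}

\section{A sampling inequality in the Fourier algebra}

We return to the original scale. Let $X=B^H+b$, with $b$ an $H$-H\"older function on $\R$, and let $\mu$ be given by Lemma \ref{measure}. For $k\ge2$ put $r_k=2^{-Hk}$, and fix a maximal $2^{-k}$-separated set $T_k\subset E$. For $t\in T_k$ define
\[
I_t=[t-2^{-k},t+2^{-k}],\qquad \mu_t=\mu|_{I_t}/\mu(I_t),\qquad \Gamma_t=X(I_t)^{(r_k)} .
\]
The two quantities to be compared are
\[
\W_k(g)=r_k^{-d}\sum_{t\in T_k}\int_{\Gamma_t}|g(x)|^2\,dx,\qquad
\Q_k(g)=\sum_{t\in T_k}\int|g(X(s))|^2\,\mu_t(ds).
\]
Set $\kappa=d+2+8/(H\beta)$, so that $k^\kappa=k^{d+2}\Lambda$, and
\[
\mathsf w_k(\xi)=\min\{1,k^\kappa r_k(1+|\xi|)\},\qquad \|g\|_k=\int|\widehat g(\xi)|\,\mathsf w_k(\xi)\,d\xi .
\]

\begin{theorem}\label{sampling}
Let $p\ge1$. Almost surely there is a finite constant $C$ such that, for all large $k$ and all $g\in A$ with $\int|\xi||\widehat g(\xi)|\,d\xi\le2^{pk}$,
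\begin{equation}\label{samp}
\W_k(g)\le k^\kappa\big(\Q_k(g)+2^{-k}\big)+Ck^2\|g\|_k^2 .
\end{equation}
\end{theorem}

\begin{remark}
The function $g$ may depend on the path. The weight $\mathsf w_k$ discounts low frequencies, and this is needed in Section 5. It is obtained by sampling differences of $g$, taken with respect to a point that the path visited slightly earlier.
\end{remark}

\begin{proof}[Proof of Theorem \ref{sampling}]
Write $\tau=2^{-k}$. By uniform perfectness, for large $k$ we can assign to each $t\in T_k$ a partner $t^*\in T_k$ with
\[
(\Lambda+2)\tau\le|t-t^*|\le C\Lambda\tau .
\]
Each point is the partner of at most $C\Lambda$ points. Let $T_k^-$ be the set of $t$ with $t^*<t$, and let $\W_k^-$ be the corresponding part of $\W_k$. It suffices to prove that, almost surely, for all large $k$ and all $g\in A$ with $\widehat g$ supported in $\{|\xi|\le2^{(p+1)k}\}$,
\begin{equation}\label{half}
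\W_k^-(g)\le Ck^d\Lambda\,\Q_k(g)+Ck^2\|g\|_k^2 .
\end{equation}
Indeed, $B^H(3-\cdot)-B^H(3)$ is again a fractional Brownian motion on $[0,3]$. The class of functions $g$ and the norm $\|\cdot\|_k$ are invariant under translations of $\R^d$. So \eqref{half}, applied after the reflection $t\mapsto3-t$, gives the same bound for $\W_k-\W_k^-$. Next, for $g$ as in the theorem, the part of $g$ with frequencies beyond $2^{(p+1)k}$ is bounded by $2^{-k}$. By \eqref{good} below, its contribution to $\W_k$ or to $\Q_k$ is at most $Ck^d2^{-k}$; for $\Q_k$ it is at most $C2^{-k}$. Since $k^\kappa=k^{d+2}\Lambda$, we obtain \eqref{samp}.

To prove \eqref{half} we may assume, by \eqref{mvn}, that $X=R+b$. Let
\[
\X=\{(z,x)\in\R^{2d}:\ |z|,|x|\le2^k,\ |x-z|\le k^\kappa r_k\}.
\]
The process $X$ has the almost sure modulus of continuity $C\rho^H\sqrt{\log(1/\rho)}$ on $[1/2,3]$. Hence almost surely, for all large $k$ and all $t\in T_k$,
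\begin{equation}\label{good}
X(I_{t^*})\times\Gamma_t\subset\X\qquad\text{and}\qquad r_k^{-d}\int_{\Gamma_t}dx\le k^d .
\end{equation}
Define random measures on $\X$ by
\begin{align*}
\omega_1(G)&=\sum_{t\in T_k^-}\int\Big(r_k^{-d}\int_{\Gamma_t}\one_G(X(s'),x)\,dx\Big)\,\mu_{t^*}(ds'),\\
\omega_2(G)&=\sum_{t\in T_k^-}\iint\one_G(X(s'),X(s))\,\mu_t(ds)\,\mu_{t^*}(ds').
\end{align*}

Fix a Borel set $G\subset\X$, and fix points $s_t\in E\cap I_t$ and $s_t'\in E\cap I_{t^*}$ for $t\in T_k^-$. Then $s_t'\le s_t-\Lambda\tau$ and $I_t\subset[s_t-2\tau,s_t+2\tau]$. The rescaled process $r_k^{-1}X(\tau\,\cdot)$ has the form considered in Section 3, with the same H\"older constant for the drift. By \eqref{assouad}, the times $s_t/\tau$ satisfy the counting condition of that section, with $D$ independent of all our choices. Thus Proposition \ref{sausage} applies to the functions $h_t(y)=\one_G(X(s_t'),r_ky)$, and gives
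\[
\Big\|\sum_tr_k^{-d}\int_{\Gamma_t}\one_G(X(s'_t),x)\,dx-C\sum_t\one_G(X(s_t'),X(s_t))\Big\|_*\le C .
\]
Integrating in the points $(s_t,s_t')$ against the product of the measures $\mu_t\otimes\mu_{t^*}$, we get
\begin{equation}\label{sets}
\|\omega_1(G)-C\omega_2(G)\|_*\le C .
\end{equation}

Let $\Theta=\{|\xi|\le2^{(p+1)k}\}\times[0,2\pi]$, and define
\[
\Phi\big((\xi,\theta),(z,x)\big)=\frac{\cos(\xi\cdot x+\theta)-\cos(\xi\cdot z+\theta)}{2\mathsf w_k(\xi)} .
\]
We have $|\Phi|\le1$ on $\Theta\times\X$. Since $\mathsf w_k\ge2^{-k}$, the assumptions of Proposition \ref{entropy} on $\X$, $\Theta$ and $\Phi$ hold with $M=2^{Ck}$. By \eqref{sets}, the remaining assumption holds for constant multiples of $\omega_1$ and $\omega_2$. By the Borel--Cantelli lemma, the conclusion of the proposition holds almost surely for all large $k$.

If $g\ne0$ is as in \eqref{half}, the real and imaginary parts of $(g(x)-g(z))/(2\|g\|_k)$ are averages of $\Phi$ against probability measures on $\Theta$. Also $\omega_1(\X)\le Ck^d2^k\le M^2$ by \eqref{good}. Hence
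\[
\int|g(x)-g(z)|^2\,d\omega_1\le C\int|g(x)-g(z)|^2\,d\omega_2+Ck^2\|g\|_k^2 .
\]
The bound on the number of points with a given partner, together with \eqref{good}, gives
\[
\int|g(x)-g(z)|^2\,d\omega_2\le C\Lambda\,\Q_k(g),\qquad \int|g(z)|^2\,d\omega_1\le Ck^d\Lambda\,\Q_k(g).
\]
Finally $\W_k^-(g)=\int|g(x)|^2\,d\omega_1$ by \eqref{good}, and \eqref{half} follows.
\end{proof}

\section{Spectral synthesis for fractional Brownian images}

We can now prove the main result.

\begin{theorem}\label{main}
Let $B^H$ be a fractional Brownian motion in $\R^d$, $d\ge1$, with Hurst index $H\in(0,1)$. Let $E\subset[0,\infty)$ be a uniformly perfect compact set, and let $b:E\to\R^d$ be H\"older continuous of order $H$. Assume that
\[
H\le1/2\qquad\text{or}\qquad\dim_AE<2-2H .
\]
Then $(B^H+b)(E)$ is almost surely a set of spectral synthesis for $A(\R^d)$.
\end{theorem}

Before the proof we make some reductions and introduce the mollifiers. Synthesis is preserved by invertible affine maps of $\R^d$. By self-similarity and stationarity of increments, we may therefore assume that $E\subset[1,2]$. We extend $b$ to an $H$-H\"older function on $\R$, choose $\beta$ satisfying \eqref{assouad} and \eqref{hyp}, and keep the notation of Section 4. Put $K=X(E)$, and let $\nu$ be the image of $\mu$ under $X$. By Lemma \ref{decay} in Appendix B, there is a deterministic $\varepsilon_1\in(0,1]$ such that almost surely
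\begin{equation}\label{fourier}
|\chi_\nu(\xi)|\le C(1+|\xi|)^{-\varepsilon_1}\qquad(\xi\in\R^d).
\end{equation}

Let $\phi$ be a smooth even probability density supported in $\{|x|\le1-2^{-H}\}$, and let $\phi_k(x)=r_k^{-d}\phi(x/r_k)$. For $k<j\le\infty$, let $\psi_{k,j}$ be the convolution of the $\phi_n$ with $k\le n<j$. This is a probability density, bounded by $Cr_k^{-d}$ and supported in $\{|x|\le r_k\}$. For $f\in A$ put $f_k=\psi_{k,\infty}*f$. Then $f_k\to f$ in $A$, and
\begin{equation}\label{moll}
f_k=\psi_{k,j}*f_j\quad(k<j<\infty),\qquad |\widehat{f_k}(\xi)|\le\frac{C|\widehat f(\xi)|}{1+r_k|\xi|}.
\end{equation}

The next lemma is the Beurling--Pollard argument in the form that we need.

\begin{lemma}\label{BP}
If $S$ is a pseudomeasure supported by $K$, $f\in A$ and $j>k$, then
\[
|\langle S,f_k\rangle|\le C\|S\|\,\W_k(f_j)^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $\Psi=S*\psi_{k,j}$ is smooth and supported in $K^{(r_k)}\subset\bigcup_{t\in T_k}\Gamma_t$. The Fourier transform of $S$ is bounded, so Plancherel's theorem gives $\|\Psi\|_2\le C\|S\|\|\psi_{k,j}\|_2\le C\|S\|r_k^{-d/2}$. By \eqref{moll}, $\langle S,f_k\rangle=\int\Psi f_j$. Now apply the Cauchy--Schwarz inequality.
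\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an integer $p\ge2$ with $pH\varepsilon_1\ge\alpha$. Fix a path for which \eqref{fourier} and the conclusion of Theorem \ref{sampling} hold. The rest of the argument is deterministic. Let $f\in A$ vanish on $K$; constants may now depend on $f$ and on the path. By \eqref{moll}, $\int|\xi||\widehat{f_n}|\le C2^{Hn}\le2^n$ for large $n$. So Theorem \ref{sampling} applies to $f_n$ at level $k$ whenever $k$ is large and $k\le n\le pk$.

Each $s\in E$ belongs to at least one and at most three of the intervals $I_t$, $t\in T_k$. For these intervals, $\mu(I_t)$ is comparable to $\mu(s,2^{-k})$. Hence $\Q_k(g)$ is comparable to $\int|g(X(s))|^2\mu(s,2^{-k})^{-1}\mu(ds)$, and Lemma \ref{measure} yields
\begin{equation}\label{Qs}
\Q_k(g)\le C2^{\alpha k}\int|g|^2\,d\nu,\qquad \Q_k(g)\le C2^{-\varepsilon(j-k)}\Q_j(g)\quad(j>k).
\end{equation}
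Moreover, by \eqref{moll} and Jensen's inequality,
\begin{equation}\label{QW}
\Q_k(f_k)\le C\,\W_k(f_j)\qquad(j>k).
\end{equation}

\emph{Step 1: a polynomial bound.} We have $|f_n|^2\le\psi_{n,\infty}*|f|^2$, and $|f|^2$ vanishes on the support of $\nu$. Also $|f|^2\in A$, with norm at most $\|f\|_A^2$. Therefore, by \eqref{fourier},
\[
\int|f_n|^2\,d\nu\le\int\big(\psi_{n,\infty}*|f|^2-|f|^2\big)\,d\nu
\le\|f\|_A^2\,\sup_\xi\min\{2,r_n|\xi|\}\,|\chi_\nu(\xi)|\le Cr_n^{\varepsilon_1}.
\]
By the choice of $p$ and \eqref{Qs}, it follows that $\Q_j(f_{pj})\le C$. Now \eqref{QW} and Theorem \ref{sampling} give, for large $j$,
\begin{equation}\label{poly}
\Q_j(f_j)\le C\,\W_j(f_{pj})\le Cj^\kappa+Cj^2\|f\|_A^2\le Cj^\kappa .
\end{equation}

\emph{Step 2: a second application at a nearby scale.} Let $\kappa'=(2\kappa+1)/\varepsilon$ and
\[
j(k)=k+\lceil\kappa'\log_2k\rceil,\qquad a_k=\|f_{j(k)}\|_k .
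\]
For large $k$ we have $j(k)\le2k$. By \eqref{Qs} and \eqref{poly}, $\Q_k(f_{j(k)})\le Ck^{-\kappa-1}$. Theorem \ref{sampling} then gives
\begin{equation}\label{key}
\W_k(f_{j(k)})\le C/k+Ck^2a_k^2 .
\end{equation}

\emph{Step 3: choice of the scales.} Define $u=u(\xi)\ge0$ by $1+|\xi|=2^{Hu}$. We have $\kappa'\ge\kappa$ and $r_k/r_{j(k)}\le2k^{\kappa'}$. Hence \eqref{moll} and the definition of $\mathsf w_k$ show that
\[
a_k\le C\int|\widehat f(\xi)|\min\{1,k^{\kappa'}2^{-H|k-u(\xi)|}\}\,d\xi .
\]
We claim that
\begin{equation}\label{overlap}
\sup_{u\ge0}\ \sum_{k\ge2}\frac{\min\{1,k^{\kappa'}2^{-H|k-u|}\}}{\log k}<\infty .
\end{equation}
The terms with $|k-u|>(2\kappa'/H)\log_2k$ are at most $C2^{-H|k-u|/2}$, so they have a bounded sum. Apart from a bounded number of small indices, the other $k$ satisfy $k/2\le u\le3k/2$. There are at most $C\log(2u)$ of these, and each has $\log k\ge c\log(2u)$. This proves \eqref{overlap}.

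Consequently $\sum_ka_k/\log k\le C\|f\|_A<\infty$. Since $\sum_k1/(k\log k)$ diverges, we must have $\liminf_kka_k=0$. By \eqref{key} and Lemma \ref{BP}, every pseudomeasure $S$ supported by $K$ satisfies
\[
|\langle S,f\rangle|=\lim_k|\langle S,f_k\rangle|\le C\|S\|\liminf_k\W_k(f_{j(k)})^{1/2}=0 .
\]
This is \eqref{def}, and the proof is complete.
\end{proof}

\begin{remark}
For $H>1/2$, the condition on $\dim_AE$ is used only to obtain $\gamma>\beta$ in Proposition \ref{sausage}. We do not know whether it is necessary; in particular, the theorem does not cover the whole path $B^H([0,1])$ for $H>1/2$. Nor do we know whether uniform perfectness can be dropped, or whether the zero set of linear Brownian motion obeys synthesis.
\end{remark}

\section{Application to Brownian paths and Salem sets}

We first answer the question raised in the introduction.

\begin{corollary}
Let $B$ be a Brownian motion in $\R^d$.
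\begin{itemize}
\item[i)] For every $d\ge1$ and $T>0$, the path $B([0,T])$ is almost surely a set of spectral synthesis.
\item[ii)] If $d\ge3$, the same holds for the closed set $B([0,\infty))$.
\end{itemize}
In each case, almost surely, every bounded measurable function whose spectrum lies in the set belongs to the weak-star closed span of the exponentials with frequencies in that set.
\end{corollary}

\begin{proof}
Assertion i) is Theorem \ref{main} with $H=1/2$. For ii), fix a transient path for which i) holds for all integers $T$. Let $S$ be supported by $B([0,\infty))$, and let $f\in A$ vanish there. Choose compactly supported $e_n\in A$ with $e_nf\to f$ in $A$. By transience, the pseudomeasure $e_nS$ is supported by $B([0,T])$ for some integer $T$. So $\langle S,e_nf\rangle=0$, and we let $n\to\infty$. The last assertion is the dual form of \eqref{def}.
\end{proof}

Schwartz's counterexample is the normal derivative of the surface measure of the sphere. It is a pseudomeasure because that measure has Fourier transform $O(|\xi|^{-1})$. On fractional Brownian images such derivatives also exist, but they do not obstruct synthesis.

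\begin{corollary}
Let $0<s<d$. Choose $H\le1/2$ with $Hs<1$, and let $E$ be an Ahlfors--David regular Cantor set of dimension $Hs$. Then $K=B^H(E)$ is almost surely a Salem set of dimension $s$ and a set of spectral synthesis. If $s>2$, then $K$ carries a probability measure whose first order partial derivatives are all pseudomeasures. These derivatives lie in the weak-star closure of the finitely supported measures on $K$.
\end{corollary}

\begin{proof}
By Kahane's theorem \cite[Chapter 18]{Kah85}, almost surely $K$ has Hausdorff dimension $s$ and, for each $s'<s$, carries a probability measure with Fourier transform $O(|\xi|^{-s'/2})$. When $s>2$, take $s'=2$. The first derivatives of the resulting measure are supported by $K$ and have bounded Fourier transforms. The remaining assertions follow from Theorem \ref{main}.
\end{proof}

\section{Appendixes}

\subsection{Appendix A}
Here we prove \eqref{tail} for $i=2$. Bounding a greedy partition by Gaussian concentration is an idea of Cass, Litterer and Lyons \cite{CLL}.

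\begin{lemma}\label{cross}
We have $\PP(Z_{n,2}\ge z)\le Ce^{-cz}$ for $z\ge1$, with constants depending only on $d$ and $H$.
\end{lemma}

\begin{proof}
After a time shift, $R_{n,2}$ on $J_n$ has the law of $R$ on $[2,6]$. For an integer $z\ge1$, let
\[
M_z=\sup\sum_{j=1}^ze_j\cdot\big(R(t_j)-R(t_{j-1})\big),
\]
where the supremum is over $2\le t_0\le\dots\le t_z\le6$ and unit vectors $e_j$. Then $\PP(Z_{n,2}\ge z+1)\le\PP(M_z\ge z)$. The H\"older seminorm of order $H/2$ of $R$ on $[2,6]$ is integrable, so $\E M_z\le Cz^{1-H/2}$.

By \eqref{mvn}, the variance of each sum is at most that of the same sum for $B^H$. It is therefore at most $\sum_{j,l}|c_{jl}|$, where $(c_{jl})$ is the covariance matrix of the increments of one coordinate of $B^H$. If $H\ge1/2$, all the $c_{jl}$ are non-negative, and their sum is the variance of the total increment, which is bounded. If $H<1/2$, the off-diagonal entries are non-positive and $\sum c_{jl}\ge0$, so $\sum|c_{jl}|\le2\sum c_{jj}\le Cz$. In both cases the variance is at most $Cz$. The Borell--TIS inequality \cite[Theorem 2.1.1]{AT} now gives $\PP(M_z\ge z)\le e^{-cz}$ for large $z$.
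\end{proof}

\subsection{Appendix B}
Without drift, the following lemma is contained in Kahane's estimates \cite{Kah85}. We need only some positive exponent, for which a short martingale argument suffices.

\begin{lemma}\label{decay}
Let $\nu$ be the image of $\mu$ under $X=B^H+b$. Then \eqref{fourier} holds almost surely with $\varepsilon_1=\min\{1,\varepsilon/(8H)\}$.
\end{lemma}

\begin{proof}
By \eqref{mvn} we may assume that $X=R+b$. Fix $|\xi|\ge1$ and let $m=|\xi|^{-1/(2H)}$. Put
\[
L_l=[1+lm,\,1+(l+1)m),\qquad V_l=\int_{L_l}e^{i\xi\cdot X(s)}\,\mu(ds)\qquad(l\ge0).
\]
Then $\chi_\nu(\xi)=\sum_lV_l$ and $|V_l|\le\mu(L_l)\le Cm^\varepsilon$. For $s\in L_l$, each coordinate of $X(s)$ has conditional variance at least $m^{2H}$ given $\F_{1+(l-1)m}$. Hence
\[
\big|\E[V_l\mid\F_{1+(l-1)m}]\big|\le\mu(L_l)e^{-|\xi|/2}.
\]
After these conditional expectations are subtracted, the terms with $l$ even are martingale differences, and so are those with $l$ odd. Since $\sum_l\mu(L_l)^2\le Cm^\varepsilon$, Azuma's inequality gives
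\[
\PP\big(|\chi_\nu(\xi)|>m^{\varepsilon/4}+e^{-|\xi|/2}\big)\le C\exp(-cm^{-\varepsilon/2}).
\]
Apply this at the points of a $2^{-n}$-net of $\{2^n\le|\xi|\le2^{n+1}\}$, which can be chosen with at most $C4^{nd}$ points. The resulting probabilities are summable in $n$. Since $\nu$ has compact support, $\chi_\nu$ is Lipschitz, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\end{document}
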